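\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbf B}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
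\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title{Rodier type theorem without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be any irreducible supercuspidal representation of the Levi subgroup $M$ of a parabolic subgroup $P$ in a reductive $p$-adic group $G$, or in a finite central cover of such a group. We determine the Jordan--H\"older constituents of $\Ind_P^G(\rho)$, their multiplicities, and the composition factors of their Jacquet modules. The answer depends only on the zeros and poles at $\rho$ of the co-rank one Plancherel measures, and on an $R$-group with its cocycle. The regions that index the constituents in the theorems of Rodier and Luo, where $\rho$ is regular, are replaced by the canonical basis of an explicit bilinear form on chambers. No assumption on Hecke algebra parameters is needed. We also find exactly when Rodier's original formula holds.
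\end{abstract}
\maketitle

\section{Introduction}

Every irreducible smooth representation of a reductive $p$-adic group $G$ is a constituent of a generalized principal series $\Ind_P^G(\rho)$, with $P=MN$ and $\rho$ supercuspidal. The set $JH(\Ind_P^G(\rho))$ of constituents has a uniform description in two cases.
\begin{itemize}
\item \emph{Unitary $\rho$}: it is described by the Knapp--Stein $R$-group.
\item \emph{Regular $\rho$}: when $W_\rho=\{w\in N_G(M)/M: w\rho\simeq\rho\}$ is trivial, the constituents correspond to the regions cut out by the walls of co-rank one reducibility, and the Jacquet module of a constituent is the sum over the Weyl chambers in its region. This is due to Rodier \cite{Ro} for principal series of split groups, and to Luo \cite{Luo1} in general, covering groups included.
\end{itemize}
For other $\rho$ there is an irreducibility criterion \cite{Luo2}. This leaves the question:
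\[
Q:\quad\text{What is the Rodier type theorem for an arbitrary supercuspidal $\rho$?}
\]
We answer it for all reductive groups and their finite central covers.

Write $\rho=\rho_0\otimes\chi_\lambda$ with $\rho_0$ unitary and $\lambda\in E:=\mathfrak a_M^*$. Regard the relative coroots $\alpha$ as linear forms on $E$, let $\mu_\alpha$ be the co-rank one Plancherel measures, and put
\[
R=\{\alpha:\mu_\alpha(\rho)=0\},\qquad S=\{\alpha:\mu_\alpha(\rho)=\infty,\ \alpha(\lambda)>0\}.
\]
The set $R$ is a root system. With $W_R$ its Weyl group and $\fr$ the stabilizer in $W_\rho$ of a positive system $R^+$, we have $W_\rho=W_R\rtimes\fr$. The failure of $\rho$ to extend to its stabilizer gives a $2$-cocycle $\natural$ on $\fr$ (see \eqref{cocycle}).

The hyperplanes $\ker\alpha$, $\alpha\in R\cup S$, cut $E$ into \emph{facets}. The open facets are the \emph{chambers}. For a parabolic subgroup $Q$ with Levi factor $M$, let $C_Q$ be the chamber containing the dominant cone of $Q$. Let $d_S(C,C')$, resp.\ $d_R(C,C')$, count the hyperplanes of $S$, resp.\ $R$, that separate $C$ from $C'$. On the $\Q(v)$-vector space with the chambers as a basis, define a symmetric bilinear form by
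\begin{equation}\label{form}
(C,C')=\sum_{w\in W_R}v^{\,d_S(C,wC')-2d_R(C,wC')}.
\end{equation}
Let $U$ be the quotient by its radical. Then $wC=C$ in $U$ for $w\in W_R$. Since $(C,-C')(v)=v^{|S|-|R|}(C,C')(v^{-1})$, there is an involution $x\mapsto\bar x$ of $U$ that fixes the chambers and sends $v$ to $v^{-1}$.

Call a facet $\Omega$ \emph{admissible} if it lies in no hyperplane of $S$. Its pointwise stabilizer $W_\Omega\subset W_R$ is a reflection group, which permutes transitively the chambers $C$ whose closure contains $\Omega$. For such $C$ we set
\[
\Omega:=C/[W_\Omega]\in U,\qquad\text{where }[W]:=v^{-\ell(w_0)}\sum_{w\in W}v^{2\ell(w)}.
\]
Let $\cU$ be the $\Z[v^{\pm1}]$-span of the admissible facets. For $x\in\cU$ the integer $n(x)=(x,C)|_{v=1}$ does not depend on $C$, because $n(\Omega)=|W_R|/|W_\Omega|$. Put
\[
\B=\{b\in\cU:\ \bar b=b,\ \ (b,b)\in1+v\Z[[v]],\ \ n(b)>0\}.
\]
The group $\fr$ acts on $\B$, and we write $\fr_b$ for the stabilizer of $b$.

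\begin{thm}[Rodier type structure theorem]\label{main}
Let $\rho$ be any irreducible supercuspidal representation of $M$.
\begin{enumerate}[(i)]
\item The set $\B$ is a $\Z[v^{\pm1}]$-basis of $\cU$. If we write $C=\sum_b m_b(C)\,b$ for a chamber $C$, then $m_b(C)$ and $(b,C)$ lie in $\N[v^{\pm1}]$.
\item There is a bijection $(b,\eta)\mapsto\pi_{b,\eta}$ onto $JH(\Ind_P^G(\rho))$. Here $b$ runs over representatives of the $\fr$-orbits in $\B$, and $\eta$ over the simple modules of the twisted group algebra $\C[\fr_b,\natural]$.
\item For every parabolic subgroup $Q$ with Levi factor $M$, the multiplicity of $\rho$ in the Jacquet module $r_Q(\pi_{b,\eta})$ is
\[
\dim\eta\sum_{b'\in\fr b}m_{b'}(C_Q)\big|_{v=1}.
\]
\item The multiplicity of $\pi_{b,\eta}$ in $\Ind_P^G(\rho)$ is $\dim\eta\cdot|\fr b|\cdot n(b)$. More precisely, $\Ind_P^G(\rho)$ has a finite decreasing filtration with semisimple layers, such that the multiplicity of $\pi_{b,\eta}$ in the $j$-th layer is the coefficient of $v^j$ in $\dim\eta\sum_{b'\in\fr b}(b',-C_P)$.
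\end{enumerate}
\end{thm}

Part (iii) gives all composition factors of $r_P(\pi)$, since $[r_P(\pi):w^{-1}\rho]=[r_{wP}(\pi):\rho]$. The set $\B$ is obtained from \eqref{form} by a finite computation (Remark \ref{algo}). If $\rho$ is regular, then $R=\emptyset$, $\fr=1$ and $(C,C')=v^{d_S(C,C')}$. So $\B$ is the set of chambers and we recover the theorem of Rodier and Luo. If $\rho$ is unitary, then $S=\emptyset$, $\B$ has one element, and we recover the $R$-group decomposition.

As an application we find the exact range of the classical statement.

\begin{thm}\label{range}
The following are equivalent.
\begin{enumerate}[(a)]
\item There is a bijection $\Gamma\mapsto\pi_\Gamma$ from the components of $E-\bigcup_{\alpha\in S}\ker\alpha$ onto $JH(\Ind_P^G(\rho))$ such that, in the Grothendieck group, $r_P(\pi_\Gamma)=\sum w^{-1}\rho$, summed over the $w\in N_G(M)/M$ with $C_{wP}\subset\Gamma$.
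\item $\fr=1$, and $W_R$ fixes every element of $S$.
\end{enumerate}
\end{thm}

Let us compare with earlier work beyond the regular case. For Hecke algebras with equal parameters, \eqref{form} is, up to normalization, the form that Lusztig uses to compute multiplicities \cite{Lu1,Lu2}; see also Ciubotaru \cite{Ci}. For linear $G$, Solleveld reduces the category of finite length representations to twisted graded Hecke algebras \cite{So1}, and proves a Kazhdan--Lusztig formula when these come from cuspidal local systems \cite{So2}. Lusztig's conjecture that the parameters are always of this kind is known in most cases \cite{So3,Oh} but, as far as we know, not in all. For covers, a Hecke algebra description is known for classical groups \cite{HW} and is expected in general \cite{FS}. For arbitrary parameters, geometric models were found by Kato \cite{Ka} and Varagnolo--Vasserot \cite{VV} in classical types and by Antor \cite{An} in all types. Antor also classifies the simple modules under geometric hypotheses, which he verifies there for $G_2$. What is new in Theorem \ref{main} is that it holds for every group, cover and $\rho$, with one formula in terms of $(R,S,\fr,\natural)$. It uses no information on the parameters and no classification of orbits.

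The proof has three steps, each of which builds on known ideas.
\begin{enumerate}[(1)]
\item We attach to $(R,S)$ a graded algebra $\A$ of quiver Hecke type (cf.\ \cite{VV,Sa}), and show that it is Morita equivalent to a positively graded one. For unequal parameters we use Antor's idea of working in characteristic $2$ or $3$.
\item We show that the admissible facets span the Grothendieck group of projective $\A$-modules. This is a graded, integral version of the linear independence of weight characters \cite{EM,BC}. As in \cite{BC,Lu2}, the point is that a simple module cannot be both tempered and anti-tempered unless $R$ is the whole root system.
\item We build $\A$ directly from intertwining operators, adapting the method of Heiermann \cite{He1} and Solleveld \cite{So1}. Using all parabolic subgroups with Levi factor $M$ at once, we never need $N_G(M)/M$ to be a Coxeter group.
\end{enumerate}

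Section 2 recalls the facts we use. Section 3 contains steps (1) and (2), and Section 4 contains step (3) and the proof of Theorem \ref{main}. Section 5 proves Theorem \ref{range} and works out an example. Section 6 treats square-integrability and Aubert duality.

\section{Preliminaries}

Let $F$ be a non-archimedean local field. Let $G$ be the group of $F$-points of a connected reductive group, or a finite central cover of it; for a nontrivial cover we assume $\operatorname{char}F=0$. For the basic theory we refer to \cite{BZ,Wa}, and for covers to \cite{BJ,Li,FP}.

\subsection{Relative Weyl group}
Let $X(M)_F$ be the lattice of rational characters of $M$ and $E=X(M)_F\otimes\mathbb R$. We give $E$ the inner product $\langle\,,\rangle$ induced by a Weyl-invariant one for a minimal Levi subgroup. For $\nu\in E_\C$ let $\chi_\nu$ be the associated unramified character. The group $W_M=N_G(M)/M$ acts faithfully on $E$. We choose its representatives $\dot w$ in a special maximal compact subgroup $K$ in good position.

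Let $\Phi_M^\vee$ be the set of reduced relative coroots, rescaled to be primitive in the $W_M$-stable lattice $\Hom(X(M)_F,\Z)$. Each $\alpha\in\Phi^\vee_M$ defines a Levi subgroup $M_\alpha$ in which $M$ is maximal. The set $\mathcal P(M)$ of parabolic subgroups with Levi factor $M$ is in bijection with the components of $E-\bigcup_{\alpha\in\Phi_M^\vee}\ker\alpha$. So we may speak of adjacent parabolic subgroups and of galleries. Give the wall $\ker\alpha$ the weight $\frac12(\dim M_\alpha-\dim M)$, and let $\delta(Q,Q')$ be the total weight of the walls separating $Q$ from $Q'$.

\subsection{Co-rank one reducibility}\label{rankone}
We use the following results of Harish-Chandra and Silberger \cite{Si}. Complete proofs, valid for covers, are in \cite[Th\'eor\`eme 1.1, Corollaire 1.4]{He2}; see also \cite{FS}. The function $\nu\mapsto\mu_\alpha(\rho_0\otimes\chi_\nu)$ depends only on $\alpha(\nu)$.
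\begin{itemize}
\item If $\mu_\alpha(\rho_0)\ne0$, it has no zero or pole at real $\nu$.
\item If $\mu_\alpha(\rho_0)=0$, then $N_{M_\alpha}(M)/M$ contains a reflection $s_\alpha$, which fixes $\rho_0$. The only real zeros and poles are a double zero at $\alpha(\nu)=0$ and simple poles at $\alpha(\nu)=\pm k_\alpha$, for some $k_\alpha>0$.
\item The poles of the standard intertwining operator of $M_\alpha$ are exactly the zeros of $\mu_\alpha$, and they are simple.
\end{itemize}
Put $\Sigma=\{\alpha:\mu_\alpha(\rho_0)=0\}$. The stabilizer of $\rho_0$ in $W_M$ preserves $\Sigma$ and $k$, and it contains $s_\alpha$ for $\alpha\in\Sigma$. As $\alpha$ is primitive, $\beta-s_\alpha\beta\in\Z\alpha$ for $\beta\in\Sigma$. So $\Sigma$ is a reduced crystallographic root system in its span, and
\begin{equation}\label{RS}
R=\{\alpha\in\Sigma:\alpha(\lambda)=0\},\qquad S=\{\alpha\in\Sigma:\alpha(\lambda)=k_\alpha\}.
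\end{equation}
The group $W_\rho$ fixes $\rho_0$ and $\lambda$. Hence it preserves $\Sigma$, $k$, $R$ and $S$. It contains $W_R$, so $W_\rho=W_R\rtimes\fr$.

\subsection{Parabolic induction and Jacquet module}
Let $\cO$ be the ring of polynomial functions on $E_\C$. Let $\hO$ be its completion at $0$, with maximal ideal $\fm$ and fraction field $\cK$. Let $\hat\rho=\rho\otimes\hO$, where $m\in M$ acts by $\rho(m)\otimes\chi_\nu(m)$.

Let $\sigma$ be a representation of $M$ of finite length. Every $M$-map $\hat\rho\to\sigma$ kills some $\fm^j\hat\rho$, because the functions $\chi_\nu(z)-1$, with $z$ central in $M$, generate $\fm$. Let $M^1$ be the common kernel of the unramified characters. Then $\Hom_M(\hat\rho,\sigma)$ is the generalized eigenspace at the trivial character of the finite-dimensional $M/M^1$-module $\Hom_{M^1}(\rho,\sigma)$. Since $\rho|_{M^1}$ is projective,
\begin{equation}\label{proj}
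\sigma\mapsto\Hom_M(\hat\rho,\sigma)\ \text{ is exact, and }\ \dim\Hom_M(\hat\rho,\sigma)=[\sigma:\rho].
\end{equation}
For $Q\in\mathcal P(M)$ with opposite $\bar Q$, put $\Pi_Q=\Ind_{\bar Q}^G(\hat\rho)$. For $\pi$ of finite length, the second adjunction gives
\begin{equation}\label{adj}
\Hom_G(\Pi_Q,\pi)=\Hom_M(\hat\rho,r_Q(\pi)).
\end{equation}

For $w\in W_\rho$ choose an isomorphism $\dot w\rho\to\rho$. Together with the action of $w$ on $\hO$, it gives an isomorphism $\theta_w:\dot w\hat\rho\to\hat\rho$. Applying \eqref{proj} to the quotients $\hat\rho/\fm^j\hat\rho$, we see that $\Hom_M(\dot w\hat\rho,\hat\rho)$ is $\hO\theta_w$ for $w\in W_\rho$, and is $0$ for the other $w\in W_M$. Define $w$-semilinear $G$-isomorphisms $\Lambda_w:\Pi_Q\to\Pi_{wQ}$ by $(\Lambda_wf)(g)=\theta_wf(\dot w^{-1}g)$. As $\chi_\nu$ is trivial on $M\cap K$,
\begin{equation}\label{cocycle}
\Lambda_w\Lambda_{w'}=\natural(w,w')\Lambda_{ww'}\quad\text{with }\natural(w,w')\in\C^\times.
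\end{equation}
The cocycle in Theorem \ref{main} is the restriction of $\natural$ to $\fr$.

\subsection{Intertwining operators}\label{inter}
Let $J_{Q'Q}:\Pi_Q\otimes\cK\to\Pi_{Q'}\otimes\cK$ be the standard intertwining operator, for Haar measures on the root groups that are permuted by the $\dot w$. Call an operator \emph{regular} if it maps $\Pi_Q$ into $\Pi_{Q'}$. We use the following facts; see \cite[IV.1, IV.3]{Wa}, \cite[2.4]{Li} and \cite{BZ}.
\begin{enumerate}[(J1)]
\item $\Lambda_wJ_{Q'Q}=J_{wQ',wQ}\Lambda_w$. For adjacent $Q,Q'$ with wall $\ker\alpha$, the operator $J_{Q'Q}$ is induced from $M_\alpha$.
\item $J_{Q''Q'}J_{Q'Q}=(\prod j_\alpha)J_{Q''Q}$, the product being over the walls that separate $Q'$ from both $Q$ and $Q''$. Here $j_\alpha=j_{-\alpha}$ is a nonzero constant times $\mu_\alpha(\rho\otimes\chi_\nu)^{-1}$, and $wj_\alpha=j_{w\alpha}$ for $w\in W_\rho$.
\item (Geometric lemma.) Let $\mathcal F^d\subset r_{\bar Q'}(\Pi_Q)$ be the image of the functions supported on the $\bar Q'$-orbits of dimension $\ge d$ in $\bar Q\backslash G$. Then $\mathcal F^d/\mathcal F^{d+1}=\bigoplus\dot w\hat\rho$, summed over the $w\in W_M$ with $\delta(Q,w^{-1}Q')=d$. For such $w$, the map $f\mapsto(J_{w^{-1}Q',Q}f)(\dot w^{-1})$ kills $\mathcal F^{d+1}$, and on $\mathcal F^d$ it is the projection to $\dot w\hat\rho$.
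\end{enumerate}
Let $Q,Q'$ be adjacent with wall $\ker\alpha$. By \S\ref{rankone}, $J_{Q'Q}$ is regular if $\alpha\notin R$. If $\alpha\in R$, then $Q'=s_\alpha Q$, the operator $\alpha J_{Q'Q}$ is regular, and
\begin{equation}\label{res}
\alpha J_{Q'Q}\equiv c\,\Lambda_{s_\alpha}\pmod\alpha\qquad\text{for some }c\in\C^\times.
\end{equation}
To see this, reduce by (J1) to $G=M_\alpha$, where $J_{Q'Q}$ depends only on $\alpha(\nu)$. Its residue is nonzero. By (J3) the residue, evaluated at $1$, kills the functions supported on the open orbit. So it factors through the closed orbit, and Schur's lemma gives \eqref{res}.

\section{The chamber algebra and its canonical basis}

In this section $\Sigma\subset E^*$ is any reduced crystallographic root system, not necessarily spanning. The function $k:\Sigma\to\mathbb R_{>0}$ is Weyl-invariant, $\lambda\in E$, and $R,S$ are defined by \eqref{RS}. We work with the Weyl chambers of $\Sigma$, which we call \emph{$\Sigma$-chambers}. Each lies in a unique chamber, which we denote by the same letter. Put $S_C=\{\alpha\in S:\alpha>0\text{ on }C\}$.

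\subsection{The algebra}
Consider matrices over $\cK\rtimes W_R$ indexed by the $\Sigma$-chambers, with matrix units $e_{C'C}$ and $e_C=e_{CC}$. For $w\in W_R$ put $t_w=\sum_Ce_{wC,C}\,w$. Let $C,C'$ be adjacent, and let $\alpha\in\Sigma$ vanish on their common wall and be positive on $C$. Put
\begin{equation}\label{tau}
\tau_{C'C}=e_{C'C}\cdot\begin{cases}\alpha^{-1}(1-s_\alpha)&\text{if }\alpha\in R,\\ \alpha&\text{if }-\alpha\in S,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Let $\A$ be the algebra generated by the $\cO e_C$, the $t_w$ and the $\tau_{C'C}$. It acts faithfully on $\bigoplus_C\cO$, and $\cO^{W_R}$ is central in it.

Give degree $2$ to linear forms, degree $0$ to $W_R$, and degree $|S_C|-|S_{C'}|$ to $e_{C'C}$. Then $\A$ is graded. The element $\tau_{C'C}$ has degree $1$ across a wall of $S$, degree $-2$ across a wall of $R$, and degree $0$ across the other walls.

Given $C,C'$ and $w\in W_R$, choose any minimal gallery $\gamma$ from $C$ to $w^{-1}C'$. Let $\tau_\gamma$ be the product of the $\tau$'s along $\gamma$, and put $\psi_w=t_w\tau_\gamma\in e_{C'}\A e_C$. Its degree is $d_S(C,w^{-1}C')-2d_R(C,w^{-1}C')$.

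\begin{lem}\label{indep}
The $\psi_w$, $w\in W_R$, are linearly independent over $\cO$.
\end{lem}
\begin{proof}
Each $\tau$ is a nonzero function times a matrix unit, plus, at a wall of $R$, a function times $t_{s_\alpha}$. Expand $\psi_w$ and move the $t$'s to the left. The term with no $t_{s_\alpha}$ lies in $\cK^\times w$. Any other term is a function times some $t_y$ times a product of matrix units along a gallery from $C$ to $y^{-1}C'$. This gallery is obtained by folding $\gamma$, so it crosses fewer walls of $R$ than $\gamma$ does. Thus $\psi_w\in\cK^\times w+\sum_y\cK y$, where $d_R(C,y^{-1}C')<d_R(C,w^{-1}C')$. The system is triangular.
\end{proof}

\subsection{Positivity}
For $m\in\N[v^{\pm1}]$, we write $X^{\oplus m}$ for the corresponding sum of shifts of $X$.

\begin{prop}\label{pos}
\leavevmode
\begin{enumerate}[(a)]
\item For any choice of galleries, the $\psi_w$ form a basis of the left $\cO$-module $e_{C'}\A e_C$.
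\item There are graded projective $\A$-modules $\sP_b$, indexed by a finite set $B$, and bar-invariant $m_b(C)\in\N[v^{\pm1}]$ with $\A e_C\simeq\bigoplus_b\sP_b^{\oplus m_b(C)}$. Each $\sP_b$ occurs for some $C$. The algebra $\A^\flat=\End_\A(\bigoplus_b\sP_b)$ is non-negatively graded, and its degree zero part is $\C^B$.
\item If $R=\Sigma$, then $B$ has one element $b$, and $m_b(C)=[W_R]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E_0=\bigcap_{\alpha\in\Sigma}\ker\alpha$. Then $\A$ is the tensor product of the polynomial ring of $E_0$ and the algebras of the irreducible components of $\Sigma$. By Lemma \ref{indep}, (a) amounts to the equality
\begin{equation}\label{gd}
\gdim e_{C'}\A e_C=(C,C')/(1-v^2)^{\dim E},
\end{equation}
in which $\geq$ is already known. So all three statements are compatible with tensor products, and we may assume that $\Sigma$ is irreducible and spans $E^*$.

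\emph{A representation with weights $S$.} Let $p=3$ in type $G_2$ and $p=2$ otherwise. Let $\mathbf G$ be the simply connected group over $\overline{\mathbb F}_p$ with root system $\Sigma$ and Lie algebra $\mathfrak g$. Let $L$ be its Levi subgroup with root system $R$. If $\Sigma$ has two root lengths, then $\mathfrak g$ has a $\mathbf G$-submodule $\mathfrak n$ whose nonzero weights are the short roots \cite{Hi}; see also \cite[Introduction]{An}. Otherwise take $\mathfrak n=\mathfrak g$.

The function $k$ is constant on the nonzero weights of $\mathfrak n$, and on those of $\mathfrak g/\mathfrak n$. The group $L$ preserves the grading of both modules by the value of a weight at $\lambda$. As $k>0$, the sum $V$ of the weight spaces of $\mathfrak n\oplus\mathfrak g/\mathfrak n$ with weights in $S$ is therefore an $L$-module. Each weight has multiplicity one.

For a $\Sigma$-chamber $C$, let $B_C\subset L$ be the Borel subgroup whose roots are positive on $C$. Let $V_C\subset V$ be the sum of the weight spaces for $S_C$; it is $B_C$-stable. The variety $Y_C=L\times^{B_C}V_C$ is smooth of dimension $|R^+|+|S_C|$ and is projective over $V$. Fix $\ell\ne p$ and an isomorphism $\overline\Q_\ell\simeq\C$. Let $\cL_C$ be the direct image of $\overline\Q_\ell[\dim Y_C]$ in the $L$-equivariant derived category of $V$, and put $\cL=\bigoplus_C\cL_C$. We claim that
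\begin{equation}\label{ext}
\A\simeq\Ext^*_L(\cL,\cL).
\end{equation}

\emph{Graded dimensions.} By the equivariant form of \cite[Lemma 8.6.1]{CG}, $\Ext_L^j(\cL_C,\cL_{C'})$ is the equivariant Borel--Moore homology of $Y_C\times_VY_{C'}$ in degree $\dim Y_C+\dim Y_{C'}-j$. This variety is partitioned into pieces $Z_w$, $w\in W_R$. The piece $Z_w$ is a vector bundle with fibre $V_C\cap V_{wC'}$ over $L/(B_C\cap B_{wC'})$. So
\[
\dim Z_w=|R^+|+d_R(C,wC')+|S_C\cap S_{wC'}|.
\]
Its equivariant homology is a shift of $\cO$ and lies in even degrees, so the long exact sequences split. The contribution of $Z_w$ begins in degree
\[
j=\dim Y_C+\dim Y_{C'}-2\dim Z_w=d_S(C,wC')-2d_R(C,wC').
\]
Hence the graded dimension of $\Ext^*_L(\cL_C,\cL_{C'})$ is the right side of \eqref{gd}.

\emph{Generators.} The algebra $\Ext^*_L(\cL,\cL)$ acts on $H_L^*(V,\cL)=\bigoplus_C\cO[\dim Y_C]$. Up to sign, each generator of $\A$ acts as an element of this algebra of the same degree:
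\begin{itemize}
\item $\cO e_C$ acts by cup product with $H^*_L(Y_C)=\cO$.
\item $t_w$ comes from the isomorphisms $Y_C\simeq Y_{wC}$ given by a representative of $w$.
\item Across a wall outside $R\cup S$ we have $Y_C=Y_{C'}$.
\item Across the wall of $\alpha\in S$, one of $Y_C,Y_{C'}$ is a divisor in the other, with normal weight $\alpha$. Restriction acts by $1$ and the Gysin map by $\alpha$.
\item Across the wall of $\alpha\in R$, the space $V_C=V_{C'}$ is stable under the parabolic subgroup $H$ generated by $B_C$ and $B_{C'}$. Both $Y_C$ and $Y_{C'}$ are $\mathbb P^1$-bundles over $L\times^HV_C$. Pushing forward and pulling back acts by $\alpha^{-1}(1-s_\alpha)$.
\end{itemize}
So the image of $\Ext_L^*(\cL,\cL)$ contains $\A$. By Lemma \ref{indep}, $\A$ is at least as large as $\Ext_L^*(\cL,\cL)$ in each degree. This proves \eqref{ext} and (a).

\emph{Decomposition.} By the decomposition theorem \cite{BBD,BL}, $\cL_C=\bigoplus_{b\in B}\mathrm{IC}_b^{\oplus m_b(C)}$. Here the $\mathrm{IC}_b$ are the distinct simple equivariant perverse sheaves that occur in $\cL$. By relative hard Lefschetz, $m_b(C)$ is bar-invariant. The group $\Ext_L^j(\mathrm{IC}_b,\mathrm{IC}_{b'})$ vanishes for $j<0$ and has dimension $\delta_{bb'}$ for $j=0$. So (b) holds with $\sP_b=\Ext_L^*(\mathrm{IC}_b,\cL)$. If $R=\Sigma$, then $V=0$ and $\cL_C$ is the shifted cohomology of a flag variety. This gives (c).
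\end{proof}

Call a finite-dimensional $\A$-module \emph{nilpotent} if the linear forms act nilpotently on it. The algebra $\A^\flat$ is Morita equivalent to $\A$ (or its opposite), and is finite over $\cO^{W_R}$. By (b), the simple nilpotent $\A$-modules are therefore the graded heads $X_b$ of the $\sP_b$, and $\gdim e_CX_b=m_b(C)$.

Let $\sK$ be the Grothendieck group of finitely generated graded projective $\A$-modules. It is free over $\Z[v^{\pm1}]$ on the $[\sP_b]$. The class $[C]=[\A e_C]$ is unchanged when we apply $W_R$ or cross a wall outside $R\cup S$. So for an admissible facet $\Omega$ we can define $[\Omega]=[C]/[W_\Omega]\in\sK\otimes\Q(v)$, as in the introduction.

\subsection{Facets generate}
\begin{prop}\label{span}
The classes $[\Omega]$ of the admissible facets lie in $\sK$ and span it over $\Z[v^{\pm1}]$.
\end{prop}
\begin{proof}
For $x\in E$ let $\Sigma_x=\{\alpha\in\Sigma:\alpha(x)=0\}$, and let $\A_x$ be the algebra attached to $(E,\Sigma_x,k,\lambda)$. The $\Sigma_x$-chambers correspond to the $\Sigma$-chambers whose closure contains $x$. This identifies $\A_x$ with a graded, non-unital subalgebra of $\A$.

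Induction from $\A_x$ to $\A$ sends $[\A_xe_C]$ to $[\A e_C]$. If $y$ lies in an admissible facet for $\Sigma_x$, then for small $\epsilon>0$ the point $x+\epsilon y$ lies in an admissible facet for $\Sigma$ with the same stabilizer. So induction sends classes of admissible facets to classes of admissible facets.

Let $x$ be a generic point of an admissible facet $\Omega$. Then $\Sigma_x$ lies in the span of the roots of $R$ that vanish on $\Omega$. Hence $\Sigma_x\subset R$, and its Weyl group is $W_\Omega$. Proposition \ref{pos}(c), applied to $\A_x$, shows that $[\Omega]\in\sK$.

Let $\sK'$ be the span of the $[\Omega]$. We prove $\sK'=\sK$ by induction on $|\Sigma|$. If $R=\Sigma$, this is Proposition \ref{pos}(c). Otherwise the projection $\lambda'$ of $\lambda$ to $E_0^\perp$ is nonzero, and it is fixed by $W_R$. For $\xi=\pm\lambda'$ put
\[
h(C)=\max\{\langle y,\xi\rangle:y\in\overline C,\ |y|\le1\},\qquad h(b)=\max\{h(C):e_CX_b\ne0\}.
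\]
The form $\langle\cdot,\lambda'\rangle$ does not vanish identically on any $C$. So each $b$ has $h(b)>0$ for at least one choice of sign. It is therefore enough to fix $\xi$ and show that $[\sP_b]\in\sK'$ whenever $h(b)>0$. We use descending induction on $h(b)$.

Choose $C$ with $e_CX_b\ne0$ and $h(C)=h(b)$. Choose a unit vector $x\in\overline C$ with $\langle x,\xi\rangle=h(b)$. Then $x\notin E_0$, so $\Sigma_x\ne\Sigma$. Let $I$ be the two-sided ideal generated by the $e_{C''}$ with $h(C'')>h(b)$. We claim that
\begin{equation}\label{lang}
e_C\A e_C=e_C\A_xe_C+e_CIe_C.
\end{equation}
By Proposition \ref{pos}(a), it suffices to put each $\psi_w$ in the right side, for a gallery of our choice.

If $wx=x$, then $w$ lies in the Weyl group of $R\cap\Sigma_x$. A minimal gallery from $C$ to $w^{-1}C$ crosses only walls through $x$. So $\psi_w\in\A_x$.

If $wx\ne x$, the midpoint $z$ of $x$ and $w^{-1}x$ satisfies $\langle z,\xi\rangle=h(b)$ and $|z|<1$. Take the minimal gallery along a generic segment from a point of $C$ near $x$ to a point of $w^{-1}C$ near $w^{-1}x$. One of its $\Sigma$-chambers $C''$ contains a point $y$ so near $z$ that $\langle y,\xi\rangle/|y|>h(b)$. Then $h(C'')>h(b)$, so $\psi_w\in I$. This proves \eqref{lang}.

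If $h(b')\le h(b)$, then $I$ kills $X_{b'}$. By \eqref{lang}, the nonzero spaces $e_CX_{b'}$ with $h(b')\le h(b)$ are thus simple and pairwise non-isomorphic as modules over $e_C\A_xe_C$.

Write $e_C$ as a sum of orthogonal primitive idempotents of degree $0$ in $\A_x$, and pick a summand $f$ with $fX_b\neq0$. It acts with rank one on one simple nilpotent $e_C\A_xe_C$-module and kills the others. So $\dim fX_b=1$, and $fX_{b'}=0$ for all $b'\neq b$ with $h(b')\le h(b)$. Hence
\[
[\A f]\in v^j[\sP_b]+\sum_{h(b')>h(b)}\Z[v^{\pm1}][\sP_{b'}]\qquad\text{for some }j\in\Z.
\]
The module $\A f$ is induced from $\A_xf$, so $[\A f]\in\sK'$ by induction on $|\Sigma|$. The classes $[\sP_{b'}]$ in the sum lie in $\sK'$ by the descending induction. Hence $[\sP_b]\in\sK'$.
\end{proof}

\subsection{The canonical basis}
The last step is the usual characterization of a canonical basis by almost orthonormality, due to Kashiwara and Lusztig (cf.\ \cite[14.2]{Lu3}).

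\begin{thm}\label{canon}
The map $C\mapsto[C]$ induces an isomorphism $\cU\simeq\sK$ which carries $\B$ onto $\{[\sP_b]:b\in B\}$. For $b\in\B$, the left $\cO$-module $e_C\sP_b$ is graded free, of graded rank $(b,C)$.
\end{thm}
\begin{proof}
Define a bilinear form on $\sK$, with values in $\Z((v))$, by
\[
([\sP_b],[\sP_{b'}])=(1-v^2)^{\dim E}\gdim\Hom_\A(\sP_b,\sP_{b'})\in\delta_{bb'}+v\Z[[v]].
\]
It is nondegenerate. Since the $m_b(C)$ are bar-invariant, \eqref{gd} gives $([C],[C'])=(C,C')$. By Proposition \ref{span} the $[C]$ span $\sK\otimes\Q(v)$. So the kernel of $C\mapsto[C]$ is the radical of \eqref{form}, and $U\simeq\sK\otimes\Q(v)$. By the same proposition, $\cU\simeq\sK$. The bar involution corresponds to the antilinear involution fixing the $[\sP_b]$, since both fix the $[C]$.

The $\cO$-module $e_C\sP_b$ is a graded direct summand of a free module, so it is free. Its graded rank is $([C],[\sP_b])$. It is nonzero for some $C$, so $n([\sP_b])>0$. Thus $[\sP_b]\in\B$.

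Conversely, let $x=\sum a_b[\sP_b]\in\B$. The $a_b$ are bar-invariant, so the lowest power $v^{-d}$ occurring in them has $d\ge0$. Let $a_{b,-d}$ be its coefficient in $a_b$. The lowest term of $(x,x)$ is $v^{-2d}\sum_ba_{b,-d}^2$. This forces $d=0$ and $x=\pm[\sP_b]$. Finally $n(x)>0$ fixes the sign.
\end{proof}

From now on we identify $B$ with $\B$.

\begin{rem}\label{algo}
The basis $\B$ can be computed from \eqref{form} by linear algebra. Let $U_0$ be the set of $x\in U$ for which $(x,x)$ is regular at $v=0$. By the proof above, $U_0$ is the span of $\B$ over the local ring $\Q[v]_{(v)}$. Any orthogonal basis of $U$, rescaled by suitable powers of $v$, is a basis of $U_0$ over this ring. Then $\cU\cap U_0\cap\overline{U_0}=\Z\B$. The form is positive definite on this lattice at $v=0$, and $\pm\B$ is its set of unit vectors.
\end{rem}

\begin{lem}\label{extend}
Let a finite group $\fr$ act linearly on $E$, preserving $\Sigma$, $k$, $\lambda$ and $R^+$. Then $\fr$ acts on $\A$, the twist of $X_b$ by $r$ is $X_{rb}$, and $X_b$ extends to a module over $\A\rtimes\fr_b$.
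\end{lem}
\begin{proof}
The element $r$ acts by conjugation with $\sum_Ce_{rC,C}\,r$. This preserves the grading and sends $e_C$ to $e_{rC}$, which gives the first two claims.

The group $\fr$ preserves the positive system $R^+\cup\{\alpha\in\Sigma:\alpha(\lambda)>0\}$ of $\Sigma$. So it acts on $\Sigma$ by diagram automorphisms. Write $X_b=\bigotimes_iX_{b_i}$ according to the irreducible components $\Sigma_i$, with algebras $\A_i$. The polynomial ring of $E_0$ acts by evaluation at $0$.

The stabilizer $\fr_i$ of $\Sigma_i$ in $\fr_b$ fixes $b_i$. It acts on $\A_i$ through a subgroup of the symmetric group $\mathfrak S_3$, and all such subgroups have trivial Schur multiplier. So $X_{b_i}$ extends to $\A_i\rtimes\fr_i$. Tensor induction from $\fr_i$ to $\fr_b$, for one $i$ in each orbit of components, gives the extension of $X_b$.
\end{proof}

\section{Rodier type structure theorem}

We return to $G$ and $\rho$. Put $\Pi=\bigoplus_{Q\in\mathcal P(M)}\Pi_Q$ and $\mathcal A=\End_G(\Pi)$, and let $e_Q\in\mathcal A$ be the projection to $\Pi_Q$. We show that $\mathcal A$ is, up to Morita equivalence, a crossed product of the completion of $\A$ by $\fr$.

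\subsection{Normalized operators}
By \S\ref{rankone}, $j_\alpha$ is a Laurent series in $\alpha$. Its order is $-2$ if $\alpha\in R$, is $1$ if $\pm\alpha\in S$, and is $0$ otherwise. Fix a square root of each complex number, and use it to take square roots of unit power series. For $\alpha\in\Phi_M^\vee$ put
\[
c_\alpha=\begin{cases}1&\text{if }\alpha(\lambda)>0,\\ j_\alpha&\text{if }\alpha(\lambda)<0,\\ \sqrt{j_\alpha}&\text{if }\alpha(\lambda)=0,\ \alpha\notin R,\\ \alpha^{-1}\sqrt{-\alpha^2j_\alpha}&\text{if }\alpha\in R.\end{cases}
\]
Then $c_\alpha c_{-\alpha}=j_\alpha$, and $wc_\alpha=c_{w\alpha}$ for $w\in W_\rho$. Up to a unit, $c_\alpha$ is $\alpha^{-1}$ if $\alpha\in R$, is $\alpha$ if $-\alpha\in S$, and is $1$ otherwise.

Let $N_{Q'Q}=(\prod c_\alpha)^{-1}J_{Q'Q}$, the product being over the $\alpha$ that are positive for $Q$ and negative for $Q'$. By (J1) and (J2),
\[
N_{Q''Q'}N_{Q'Q}=N_{Q''Q},\qquad\Lambda_wN_{Q'Q}=N_{wQ',wQ}\Lambda_w.
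\]
We use the $N_{Q'Q}$ to identify all the $\Pi_Q\otimes\cK$ with one space $\mathcal V$. Then $N_{Q'Q}$ becomes a matrix unit $e_{Q'Q}$. The operator $\Lambda_w$ becomes $\sum_Qe_{wQ,Q}T_w$, for a $w$-semilinear automorphism $T_w$ of $\mathcal V$. The $T_w$ are linearly independent over $\cK$, because $W_\rho$ acts faithfully on $\cK$.

\begin{lem}\label{norm}
The $\theta_w$ can be rescaled so that $T_{wr}=T_wT_r$ for $w\in W_R$ and $r\in\fr$, the map $w\mapsto T_w$ is a homomorphism on $W_R$, and $T_rT_wT_r^{-1}=T_{rwr^{-1}}$. Moreover, for adjacent $Q,Q'$ with wall $\ker\alpha$, $\alpha\in R$, we then have $N_{Q'Q}\equiv\Lambda_{s_\alpha}\pmod\alpha$ on $\Pi_Q$.
\end{lem}
\begin{proof}
Fix $\alpha\in R$ and localize $\hO$ at the prime ideal $(\alpha)$. Over this ring, all the $N_{Q'Q}$ for adjacent $Q,Q'$ are regular. For walls other than $\ker\alpha$, this is because $J_{Q'Q}$ and $c_\beta^{-1}$ can only have poles along their own wall. For $\ker\alpha$ it follows from \eqref{res}. So the localization $\mathcal V_\alpha\subset\mathcal V$ of $\Pi_Q$ does not depend on $Q$.

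By \eqref{res}, $T_{s_\alpha}$ acts on $\mathcal V_\alpha/\alpha\mathcal V_\alpha$ by a nonzero constant. Rescale it so that this constant is $1$. This gives the last assertion. The normalization characterizes $T_{s_\alpha}$ among its scalar multiples. Hence $T_{s_\alpha}^2=1$ and $T_yT_{s_\alpha}T_y^{-1}=T_{s_{y\alpha}}$ for all $y\in W_\rho$.

These relations imply the Coxeter relations. Indeed, if $ss'$ has order $m$, the palindromic product $T_sT_{s'}\cdots T_s$ of length $2m-1$ equals $T_{s'}$. So $s_\alpha\mapsto T_{s_\alpha}$ extends to a homomorphism on $W_R$. Define $T_{wr}=T_wT_r$.
\end{proof}

For adjacent $Q,Q'$, let $\alpha$ define their wall and be positive for $Q$. Define $\tau_{Q'Q}$ by \eqref{tau}, with $T_{s_\alpha}$ in place of $s_\alpha$. Then
\begin{equation}\label{tauJ}
\tau_{Q'Q}\in\hO^\times J_{Q'Q}\quad(\alpha\notin R),\qquad
\tau_{Q'Q}=\alpha^{-1}(N_{Q'Q}-\Lambda_{s_\alpha})\in\hO^\times J_{Q'Q}+\cK\Lambda_{s_\alpha}\quad(\alpha\in R).
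\end{equation}
In both cases $\tau_{Q'Q}$ is regular, by \S\ref{inter} and Lemma \ref{norm}. So it lies in $\mathcal A$.

\begin{lem}\label{gen}
The algebra $\mathcal A$ is generated by the $\hO e_Q$, the $\Lambda_w$ for $w\in W_\rho$, and the $\tau_{Q'Q}$.
\end{lem}
\begin{proof}
Fix $Q,Q'$. For $w\in W_\rho$ let $\Psi_w=\Lambda_w\tau_\gamma$, where $\gamma$ is a minimal gallery from $Q$ to $w^{-1}Q'$. Expand by \eqref{tauJ} and fold galleries as in Lemma \ref{indep}. Using (J1) and (J2), we get
\[
\Psi_w\in\hO^\times\Lambda_wJ_{w^{-1}Q',Q}+\sum_y\cK\,\Lambda_yJ_{y^{-1}Q',Q},
\]
where $y\in W_\rho$ satisfies $\delta(Q,y^{-1}Q')<\delta(Q,w^{-1}Q')$.

By Frobenius reciprocity, $\Hom_G(\Pi_Q,\Pi_{Q'})=\Hom_M(r_{\bar Q'}(\Pi_Q),\hat\rho)$. Put $d=\delta(Q,w^{-1}Q')$. By (J3), $\Psi_w$ kills $\mathcal F^{d+1}$. On $\mathcal F^d/\mathcal F^{d+1}$ it is a unit times $\theta_w$ on the summand $\dot w\hat\rho$, and is zero on the other summands.

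Recall that $\Hom_M(\dot w\hat\rho,\hat\rho)$ is $\hO\theta_w$ for $w\in W_\rho$ and is $0$ otherwise. So a homomorphism that kills $\mathcal F^{d+1}$ can be corrected by an $\hO$-combination of the $\Psi_w$ so as to kill $\mathcal F^d$. By descending induction on $d$, the $\Psi_w$ span $\Hom_G(\Pi_Q,\Pi_{Q'})$.
\end{proof}

\subsection{The structure theorem}
Let $\A$ be the algebra of Section 3 for $(E,\Sigma,k,\lambda)$, and let $\widehat\A=\hO\otimes_\cO\A$. Let $\widetilde\A=\bigoplus_{r\in\fr}\widehat\A\,t_r$ be the crossed product, with $t_rt_{r'}=\natural(r,r')t_{rr'}$. Let $\mathcal C_\rho$ be the category of finite length representations of $G$ whose constituents all have supercuspidal support $(M,\rho)$.

\begin{thm}\label{equiv}
There is an equivalence $\mathbf F$ from $\mathcal C_\rho$ to the category of finite-dimensional right $\widetilde\A$-modules. If $C$ is the $\Sigma$-chamber containing the dominant cone of $Q$, then
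\[
\dim\mathbf F(\pi)e_C=[r_Q(\pi):\rho],\qquad\mathbf F(\Ind_{\bar Q}^G(\rho))=e_C\widetilde\A/\fm e_C\widetilde\A.
\]
\end{thm}
\begin{proof}
Regard $\Pi$ as the pro-object $(\Pi/\fm^j\Pi)_j$ of $\mathcal C_\rho$. Its endomorphism ring is $\mathcal A$, because $\Pi$ is the smooth part of the inverse limit. By \eqref{proj} and \eqref{adj}, it is projective and $\dim\Hom_G(\Pi_Q,\pi)=[r_Q(\pi):\rho]$. In particular it maps onto each of the finitely many simple objects. By Gabriel's theorem on categories of finite length \cite[IV.4]{Ga}, $\Hom_G(\Pi,-)$ is therefore an equivalence onto the finite-dimensional right $\mathcal A$-modules. By exactness it sends $\Ind_{\bar Q}^G(\rho)=\Pi_Q/\fm\Pi_Q$ to $e_Q\mathcal A/\fm e_Q\mathcal A$.

By Lemmas \ref{norm} and \ref{gen}, $\mathcal A$ and $\widetilde\A$ are both algebras of matrices over $\bigoplus_{w\in W_\rho}\cK T_w$, and their generators are given by the same formulas. The only difference is that $\mathcal A$ is indexed by $\mathcal P(M)$ and $\widetilde\A$ by the $\Sigma$-chambers.

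If $Q$ and $Q'$ lie in the same $\Sigma$-chamber, a minimal gallery between them crosses no wall of $\Sigma$. So $e_{Q'Q}\in\mathcal A$. Also, adjacent $\Sigma$-chambers contain adjacent parabolic subgroups. Hence $\mathcal A$ is obtained from $\widetilde\A$ by repeating each idempotent $e_C$ once for each $Q$ in $C$. This is a Morita equivalence, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Theorem \ref{canon} together with Proposition \ref{pos}(b).

The simple finite-dimensional right $\widehat\A$-modules are the duals $X_b^*$, $b\in\B$. By Lemma \ref{extend}, $X_b^*$ extends to the untwisted crossed product by $\fr_b$. Clifford theory now shows that the simple $\widetilde\A$-modules are the modules $X_{b,\eta}$ induced from $X_b^*\otimes\eta$, with $(b,\eta)$ as in (ii). It also gives
\begin{equation}\label{cliff}
X_{b,\eta}|_{\widehat\A}=\bigoplus_{b'\in\fr b}(X_{b'}^*)^{\oplus\dim\eta},\qquad
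X_{b'}^*\otimes_{\widehat\A}\widetilde\A=\bigoplus_\eta X_{b,\eta}^{\oplus\dim\eta}\quad(b'\in\fr b).
\end{equation}
Define $\pi_{b,\eta}$ by $\mathbf F(\pi_{b,\eta})=X_{b,\eta}$. These are the simple objects of $\mathcal C_\rho$. The first formula in \eqref{cliff} and Theorem \ref{equiv} give (iii).

Let $C$ be the $\Sigma$-chamber of $\bar P$; it lies in $-C_P$. Then $\mathbf F(\Ind_P^G(\rho))$ is induced from the graded right $\A$-module $Z=e_C\widehat\A/\fm e_C\widehat\A$. Under the graded Morita equivalence with $\A^\flat$, the module $Z$ becomes $\bigoplus_bZ\otimes_\A\sP_b$. By Theorem \ref{canon}, its $b$-component has graded dimension $(b,C)$.

The algebra $\A^\flat$ is non-negatively graded with degree zero part $\C^\B$. So the parts of degree $\ge j$ form a filtration by submodules with semisimple layers. The multiplicity of $X_b^*$ in the $j$-th layer is the coefficient of $v^j$ in $(b,C)$. Induction to $\widetilde\A$ is exact, so the second formula in \eqref{cliff} gives the filtration in (iv). Setting $v=1$ gives the multiplicities, since $n(b')=n(b)$ for $b'\in\fr b$.

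Finally $n(b)>0$, so every $\pi_{b,\eta}$ occurs in $\Ind_P^G(\rho)$. This proves (ii).
\end{proof}

The labelling by $\eta$ depends on the choice of the extensions in Lemma \ref{extend}. Another choice twists $\eta$ by a character of $\fr_b$, which does not affect (iii) or (iv).

\begin{cor}\label{length}
\leavevmode
\begin{enumerate}[(a)]
\item The cardinality of $\B$ is the rank of the matrix \eqref{form} over $\Q(v)$. The length of $\Ind_P^G(\rho)$ is $\sum_{b\in\B}n(b)\sum_\eta\dim\eta$, where $\eta$ runs over the simple $\C[\fr_b,\natural]$-modules.
\item The functions $C\mapsto m_b(C)|_{v=1}$, $b\in\B$, are linearly independent.
\item If $\fr=1$, the multiplicities of the composition factors of any $\pi\in\mathcal C_\rho$ are the unique solution of the equations
\[
\sum_b[\pi:\pi_b]\,m_b(C_Q)|_{v=1}=[r_Q(\pi):\rho],\qquad Q\in\mathcal P(M).
\]
\end{enumerate}
\end{cor}
\begin{proof}
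Part (a) follows from Theorem \ref{main}. By Proposition \ref{span}, the chambers span $\sK\otimes\Q$ after setting $v=1$. This is (b). Part (c) follows from (b) and the exactness of $r_Q$.
\end{proof}

When $\fr=1$, part (c) computes the composition factors of every standard module in $\mathcal C_\rho$. The right side of the equations is given by the geometric lemma and Theorem \ref{main} for the Levi subgroup. When $\fr\ne1$, Jacquet multiplicities do not separate the different $\eta$. In that case we obtain the composition factors of $\Ind_P^G(\rho)$, but we do not claim those of all standard modules.

\section{The range of Rodier's formula}

\begin{proof}[Proof of Theorem \ref{range}]
Every chamber has the form $C_{wP}$ with $w$ in the Weyl group of $\Sigma$. So the formula in (a) is equivalent to
\begin{equation}\label{rod}
[r_Q(\pi_\Gamma):\rho]=\#\{u\in W_\rho:uC_Q\subset\Gamma\}\qquad\text{for all }Q\in\mathcal P(M).
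\end{equation}

We begin with an observation. Suppose that a component $\Gamma$ is $W_R$-stable. Being convex, it contains a $W_R$-fixed point. The facet $b_\Gamma$ of this point has stabilizer $W_R$, and $C=[W_R]\,b_\Gamma$ in $U$ for every chamber $C\subset\Gamma$. For two such components, \eqref{form} gives
\[
(b_\Gamma,b_{\Gamma'})=v^{d_S(\Gamma,\Gamma')}\Big/\sum_{w\in W_R}v^{2\ell(w)}.
\]
Also $n(b_\Gamma)=1$. So the $b_\Gamma$ are distinct elements of $\B$.

Assume (b). Then every component is $W_R$-stable. The $b_\Gamma$ span $U$, so they make up all of $\B$. Theorem \ref{main}(iii) now gives \eqref{rod}.

Assume (a). The component $\Gamma_+$ containing $\lambda$ is $W_\rho$-stable, so $b_+=b_{\Gamma_+}$ is fixed by $\fr$. Take $Q$ with $C_Q\subset\Gamma_+$. By Theorem \ref{main}(iii), the only constituents with $[r_Q(\pi):\rho]\ne0$ are the $\pi_{b_+,\eta}$, and for them this multiplicity is $|W_R|\dim\eta$. By \eqref{rod}, some $\eta$ has $\dim\eta=|\fr|$. But $(\dim\eta)^2\le|\fr|$, so $\fr=1$.

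For $w\in W_R$, \eqref{rod} shows that $\pi_\Gamma$ and $\pi_{w\Gamma}$ have the same Jacquet multiplicities. By Corollary \ref{length}(c) they are isomorphic, so $w\Gamma=\Gamma$ for every $\Gamma$. Hence for $\alpha\in S$, the forms $\alpha$ and $w\alpha$ have the same sign on every component. Since $\Sigma$ is reduced, $w\alpha=\alpha$.
\end{proof}

\begin{exa}
We check Theorem \ref{main} against a known case (cf.\ \cite{Ci}). Let $G$ be split of type $G_2$, with short simple coroot $\alpha$ and long simple coroot $\beta$. Let $M$ be a maximal split torus and $\rho=\chi_\lambda$, where $\alpha(\lambda)=0$ and $\beta(\lambda)=1$. Then
\[
R=\{\pm\alpha\},\qquad S=\{\beta+i\alpha:0\le i\le3\},\qquad\fr=1.
\]
For $0\le i\le4$, let $C_i$ be the chamber in the half-plane $\alpha>0$ on which exactly $i$ elements of $S$ are positive. Then
\[
(C_i,C_j)=v^{|i-j|}+v^{\min(i+j,\,8-i-j)-2}.
\]
One checks that $\B$ consists of
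\[
b_0=\frac{C_0}{v+v^{-1}},\quad b_1=C_1-b_0,\quad b_2=C_2,\quad b_3=C_3-b_4,\quad b_4=\frac{C_4}{v+v^{-1}}.
\]
The values of $n$ are $1,1,2,1,1$. So the principal series has length six and five distinct constituents, whose Jacquet modules have dimensions $3,1,2,1,3$. By contrast, the walls of $S$ cut $E$ into eight regions.
\end{exa}

\section{Square-integrability and Aubert duality}

Let $\operatorname{supp}(b)$ be the union of the closed chambers $\overline C$ with $m_b(C)\ne0$.

\begin{prop}
The representation $\pi_{b,\eta}$ is tempered if and only if $\langle\lambda,x\rangle\ge0$ for all $x\in\operatorname{supp}(b)$. It is square-integrable modulo the center if and only if, in addition, the inequality is strict for $x\notin\mathfrak a_G^*$.
\end{prop}
\begin{proof}
We use Casselman's criterion (\cite[III]{Wa}, \cite{BJ}), conjugating each exponent to that of $\rho$. It says that $\pi$ is tempered if and only if $\lambda$ is a non-negative combination of the simple roots of $Q$ whenever $[r_Q(\pi):\rho]\neq0$. For square-integrability the coefficients must be positive. The cone of non-negative combinations is dual to the dominant cone of $Q$. Now apply Theorem \ref{main}(iii), and note that $\fr$ fixes $\lambda$.
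\end{proof}

The map $C\mapsto-C$ preserves \eqref{form}. So it induces an involution $b\mapsto b^-$ of $\B$ that commutes with $\fr$.

\begin{prop}
Let $G$ be linear. The Aubert dual of $\pi_{b,\eta}$ is some $\pi_{b',\eta'}$ with $b'\in\fr b^-$ and $\dim\eta'=\dim\eta$.
\end{prop}
\begin{proof}
By \cite[Th\'eor\`eme 1.7]{Au}, the Aubert dual $\pi'$ of $\pi$ satisfies $[r_Q(\pi'):\rho]=[r_{\bar Q}(\pi):\rho]$. We have $m_b(-C)=m_{b^-}(C)$. The claim follows from Theorem \ref{main}(iii) and Corollary \ref{length}(b).
\end{proof}

\begin{thebibliography}{BBD}
\bibitem[An]{An} J. Antor, \emph{Geometric realizations of affine Hecke algebras with unequal parameters}, arXiv:2505.02942.
\bibitem[Au]{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).
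\bibitem[BJ]{BJ} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).
\bibitem[BC]{BC} D. Barbasch and D. Ciubotaru, \emph{Hermitian forms for affine Hecke algebras}, arXiv:1312.3316.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BL]{BL} J. Bernstein and V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, 1994.
\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[Ci]{Ci} D. Ciubotaru, \emph{Multiplicity matrices for the affine graded Hecke algebra}, arXiv:0801.1526.
\bibitem[EM]{EM} S. Evens and I. Mirkovi\'c, \emph{Fourier transform and the Iwahori--Matsumoto involution}, Duke Math. J. 86 (1997).
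\bibitem[FS]{FS} J. Flikkema and M. Solleveld, \emph{Intertwining operators for representations of covering groups of reductive $p$-adic groups}, arXiv:2502.18128.
\bibitem[FP]{FP} D. Fr\u a\c til\u a and D. Prasad, \emph{Homological duality for covering groups of reductive $p$-adic groups}, Pure Appl. Math. Q. 18 (2022).
\bibitem[Ga]{Ga} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France 90 (1962).
\bibitem[He1]{He1} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).
\bibitem[He2]{He2} V. Heiermann, \emph{Sur quelques r\'esultats de Harish-Chandra pour les repr\'esentations des groupes $p$-adiques, \'elargis aux extensions centrales}, arXiv:2506.21334.
\bibitem[HW]{HW} V. Heiermann and C. Wu, \emph{Intertwining algebras and affine Hecke algebras for finite central extensions of classical $p$-adic groups with application to metaplectic groups}, arXiv:2508.04303.
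\bibitem[Hi]{Hi} G. Hiss, \emph{Die adjungierten Darstellungen der Chevalley-Gruppen}, Arch. Math. 42 (1984).
\bibitem[Ka]{Ka} S. Kato, \emph{An exotic Deligne--Langlands correspondence for symplectic groups}, Duke Math. J. 148 (2009).
\bibitem[Li]{Li} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II. Analyse harmonique locale}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[Luo1]{Luo1} C. Luo, \emph{Rodier type theorem for generalized principal series}, arXiv:1903.06887.
\bibitem[Luo2]{Luo2} C. Luo, \emph{Muller type irreducibility criterion for generalized principal series}, arXiv:1903.07278.
\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Study of perverse sheaves arising from graded Lie algebras}, Adv. Math. 112 (1995).
\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Graded Lie algebras and intersection cohomology}, Progr. Math. 284, Birkh\"auser, 2010.
\bibitem[Lu3]{Lu3} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
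\bibitem[Oh]{Oh} K. Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv:2505.16040.
\bibitem[Ro]{Ro} F. Rodier, \emph{D\'ecomposition de la s\'erie principale des groupes r\'eductifs $p$-adiques}, Lecture Notes in Math. 880, 1981.
\bibitem[Sa]{Sa} J. Sauter, \emph{Generalized quiver Hecke algebras}, arXiv:1306.3892.
\bibitem[Si]{Si} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem[So1]{So1} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, arXiv:2005.07899.
\bibitem[So2]{So2} M. Solleveld, \emph{Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture}, arXiv:2106.03196.
\bibitem[So3]{So3} M. Solleveld, \emph{Parameters of Hecke algebras for Bernstein components of $p$-adic groups}, arXiv:2103.13113.
\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and affine Hecke algebras of type B}, arXiv:0911.5209.
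\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}
\end{document}
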